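\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\avg}{avg}

\title{The Scaling Limit of the Unbiased Toom Interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

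\begin{document}
\maketitle

\begin{abstract}
We determine the fluctuations of the unbiased Toom interface anchored at the origin. Under the stationary measure, the sum of the first $L$ spins is asymptotically normal, with variance asymptotic to $(4\sqrt3/\pi^3)^{1/4}L^{1/2}(\log L)^{1/4}$. More generally, the height function, rescaled with this logarithmic correction, converges to the solution of the Edwards--Wilkinson equation. This proves a renormalization group prediction from 1992. It also shows that the marginal cubic nonlinearity fixes the scale of the fluctuations but is absent from the limit. The main tools are attractivity and hypercontractivity.
\end{abstract}

\section{Introduction}

The Toom interface is a spin exchange process which Derrida, Lebowitz, Speer and Spohn \cite{DLSS} derived as the weak noise description of a phase boundary in Toom's North-East-Center automaton. A configuration is an element $\si$ of $\{\pm1\}^\N$. Each spin of sign $\pm$ is exchanged, at rate $\lambda_\pm$, with the nearest spin of the other sign on its right. The first $L$ spins form an irreducible Markov chain for every $L$, and so the process has a unique stationary measure $\mu_\infty$. The interface itself is the graph of the height function
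\[
H_t(x)=\sum_{y=1}^x\si_t(y),\qquad H_t(0)=0 .
\]

Crawford, De Roeck and Kozma \cite{CDK} proved that far from the origin $\mu_\infty$ is locally a product measure. Nevertheless, $H(L)$ is expected to fluctuate much less than a random walk. For $\lambda_+\ne\lambda_-$ the conjectured variance is of the KPZ order $L^{2/3}$, see \cite{DLSS,BFLS}. For $\lambda_+=\lambda_-$ the symmetry $H\mapsto-H$ removes the quadratic term of the KPZ equation. In a moving frame one is then led to
\begin{equation}\label{eq:spde}
\partial_th=D\,\partial_x^2h-\gamma(\partial_xh)^3+\sqrt{2D}\,\xi ,
\end{equation}
with $\xi$ a space-time white noise. The cubic term is marginal. The calculations of Paczuski, Barma, Majumdar and Hwa \cite{PBMH}, see also Devillard and Spohn \cite{DS}, predict a variance of order $L^{1/2}(\log L)^{1/4}$. Whether the cubic term survives in a scaling limit is raised as an open question in \cite{CDK}, where it is compared to the triviality problem for $\phi^4_4$.

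We settle both questions. \emph{Throughout the paper $\lambda_+=\lambda_-=1$}; the common value only sets the unit of time.

\begin{theorem}\label{T:var}
As $L\to\infty$,
\[
\Var_{\mu_\infty}H(L)=(1+o(1))\Big(\frac{4\sqrt3}{\pi^3}\Big)^{1/4}L^{1/2}(\log L)^{1/4},
\]
and $H(L)$ divided by its standard deviation converges in law to a standard normal variable.
\end{theorem}

This is the one-point case of a limit theorem for the whole interface. Let $p_s(u)=(4\pi s)^{-1/2}e^{-u^2/4s}$. Let $\cG$ solve the Edwards--Wilkinson equation $\partial_\theta\cG=\partial_u^2\cG+\sqrt2\,\xi$ with $\cG_0=0$. Thus $\cG$ is the centered Gaussian field with
\[
\E\,\cG_\theta(u)\cG_{\theta'}(u')=\int_{|\theta-\theta'|}^{\theta+\theta'}p_s(u-u')\,ds .
\]

\begin{theorem}\label{T:EW}
Start the process from $\mu_\infty$ and put $\ell=(\sqrt3/\pi)^{1/4}L^{1/2}(\log L)^{1/4}$. As $L\to\infty$, the field
\[
\ell^{-1/2}H_{\lfloor\theta L/8\rfloor}\big(\lfloor\theta L+u\ell\rfloor\big),\qquad\theta>0,\ u\in\R,
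\]
converges to $\cG_\theta(u)$ in the sense of finite dimensional distributions, and its second moments converge as well.
\end{theorem}

Theorem \ref{T:var} follows by taking $(\theta,u)=(1,0)$, since $\Var\cG_1(0)=\sqrt{2/\pi}$.

Let us compare with earlier work. For the Toom interface, the bound $\Var H(L)\le CL$ is reported in \cite{CDK} as a consequence of that paper and \cite{CD}. Quastel and Valk\'o \cite{QV} studied the analogous problem for finite range lattice gases in equilibrium, at an inflection point of the flux. They placed the diffusivity between $\log\log t$ and $\log t$, in the sense of Laplace transforms, the prediction being $(\log t)^{1/2}$.

Gaussian limits with exact logarithmic corrections are known in a few other critical problems. Armstrong, Bou-Rabee and Kuusi \cite{ABK} treat a diffusion in a random incompressible drift, by a recursion for the diffusivity from scale to scale. The two dimensional stochastic Burgers equation is treated in \cite{CMT,CKM}, and the two dimensional asymmetric exclusion process by Moulard \cite{Mou}. In those three works the leading nonlinearity is quadratic and the invariant measure is explicit. Here the nonlinearity is cubic and $\mu_\infty$ is not explicit.

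The simulations of \cite{SBLS} fit $(\Var H(L)/\sqrt L)^4$ to $a+b\log L$ for $2^{10}\le L\le2^{18}$, and find $b=0.194\pm0.006$. The asymptotic value is $4\sqrt3/\pi^3=0.2234\ldots$. The relative difference is comparable to $1/\log L$ in that range. We prove nothing about such corrections, nor about the biased case or the two dimensional automaton.

\subsection{Proof ideas}

The mean current at magnetization $m$ is $8m/(1-m^2)=8m+8m^3+\dotsb$. Hence fluctuations travel at speed $8$, and $\gamma=8$ in \eqref{eq:spde}. Suppose that at length $\sqrt s$ the dynamics is Gaussian with diffusivity $D(s)$. The Green--Kubo formula then suggests
\begin{equation}\label{eq:flow}
D\,\frac{dD}{d\log s}=6\gamma^2\int p_1^3=\frac{32\sqrt3}{\pi}.
\end{equation}
Most of our work goes into proving an integrated form of \eqref{eq:flow} for the process on a long cycle, started from the uniform measure.

\begin{proof}[Sketch of a proof of \eqref{eq:flow}]
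Let $J$ be the logarithm of the length scale. As in \cite{LQSY,QV}, we expand functions of the spins by degree and measure them with the Dirichlet form of the symmetric exclusion process. We add two observations.

First, by attractivity, the response of the height to a change in the initial height is a \emph{nonnegative} function of the spins. Its mean is $1$ and its $L^2$ norm is at most a power of $J$. By hypercontractivity, in the form known as the level-$k$ inequality \cite[\S9.5]{OD}, its part of any bounded degree has norm only $J^{o(1)}$. This controls errors of low degree, and gives $D\le J^{1/2+o(1)}$.

Second, we replace the generator by the difference quotient $(P_t-1)/t$, averaged over $J^{3/4}$ dyadic times $t$. The errors of high degree which belong to different $t$ live on different scales. They are nearly orthogonal, so their average is small.

The averaged operator therefore acts on smooth test functions like an Ornstein--Uhlenbeck generator. We apply it to a cubic test function and pair the result with the expected integrated current. This gives the left side of \eqref{eq:flow}. Moving the operator across the pairing gives the right side.
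\end{proof}

\begin{proof}[Sketch of a proof of Theorem \ref{T:EW}]
Applied to exponential test functions, the same operator gives the Gaussian limit on the cycle. We then bound the anchored interface from above by an interface on the cycle whose initial height is conditioned to be positive but small. This shows that any limit of $H$ is stochastically below $\cG$. Since $H$ and $\cG$ are both symmetric, the limit equals $\cG$.
\end{proof}

The coupling is set up in \S\ref{S:coupling} and the first bounds are in \S\ref{S:apriori}. The averaged operator is studied in \S\ref{S:generator} and the diffusivity is computed in \S\ref{S:D}. The limit theorem is proved on the cycle in \S\ref{S:cycle} and on the half line in \S\ref{S:main}. Three lemmas which do not involve the Toom dynamics are proved in \S\ref{S:aux}.

\section{The Coupling and the Dynamics on a Cycle}\label{S:coupling}

\subsection{Conventions}

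We fix a large integer $N$ and set
\[
J=\log N,\qquad M=\exp\big((\log J)^2\big),\qquad T=N^3,\qquad n=N^{10}.
\]
Until \S\ref{S:main} we work on the cycle $\Z_n$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_q$ for the inner product and norms of the uniform measure on $\{\pm1\}^{\Z_n}$, or of the process started from it, and $\|\cdot\|=\|\cdot\|_2$. For a sequence $a(x)$ the same symbols denote $\ell^q$ norms.

We use three orders of magnitude.
\begin{itemize}
\item $A\lesssim B$ means $A\le C_\eps J^\eps B$ for every $\eps>0$. For example $\log M\lesssim1$.
\item A quantity is \emph{tiny} if it is $O(J^{-k})$ for every $k$. For example $J^CM^{-c}$ is tiny.
\item A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$. A random variable is negligible if its $L^2$ norm is. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.
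\end{itemize}
Each $L^q$ norm of each random variable below is at most a power of $N$, and we add only polynomially many errors. We therefore omit negligible errors from identities and inequalities.

Write $f=\sum_A\hat f(A)\si_A$, where $\si_A=\prod_{x\in A}\si(x)$. Let $f^{(k)}$ and $f^{(\ge k)}$ be the parts with $|A|=k$ and $|A|\ge k$, and put
\[
\kappa(f)=\sum_{|A|=3}\hat f(A),\qquad\kappa^*(f)=\sum_{|A|=3}|\hat f(A)| .
\]
We call $f$ odd if $f(-\si)=-f(\si)$, and we say that it is supported in a set if it depends only on the spins in that set. Translations act by $\tau_x\si_A=\si_{A+x}$. We write $f[a]=\sum_xa(x)\tau_xf$ and $\si[a]=\sum_xa(x)\si(x)$. If $f$ is centered and supported in an interval of length $r$, then
\begin{equation}\label{eq:local}
\|f[a]\|\le C\sqrt r\,\|f\|\,\|a\|,\qquad\kappa^*(f)\le Cr^{3/2}\|f\|.
\end{equation}

Let $\partial_yf$ be half the difference between the values of $f$ at $\si(y)=+$ and at $\si(y)=-$. Let $\nabla_yf$ be half the difference, and $\bar f_y$ half the sum, of the values of $f$ at $(\si(y),\si(y+1))=(+,-)$ and at $(-,+)$. Put $d_y=\si(y)-\si(y+1)$. In an expression $d_yB_y$ the factor $B_y$ will never depend on $\si(y)$ or $\si(y+1)$. We then have
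\begin{equation}\label{eq:leibniz}
\langle d_yB_y,f\rangle=\langle B_y,\nabla_yf\rangle,\qquad fd_y=\bar f_yd_y+\tfrac12d_y^2\,\nabla_yf .
\end{equation}
The stirring process, which exchanges each pair of neighboring spins at rate $1$, has generator $S=-\sum_yd_y\nabla_y$ and Dirichlet form $\cE(f)=\sum_y\|\nabla_yf\|^2$. Its semigroup $U_s=e^{sS}$ preserves degrees.

We use two classical inequalities, valid for $q\ge2$. Hypercontractivity \cite[Ch.~9]{OD} states that $\|f\|_q\le(q-1)^{k/2}\|f\|$ if $f$ has degree at most $k$. Burkholder's inequality \cite{Bur} gives $\|\sum\xi_i\|_q\le(q-1)(\sum\|\xi_i\|_q^2)^{1/2}$ for martingale differences $\xi_i$.

\subsection{Heights}

We use the coupling of \cite{CDK}. Each site carries a $+$ clock and a $-$ clock, both Poisson of rate $1$. An arrival at $x$ makes the spin at $x$ jump if it has the sign of the clock.

A height function for $\si$ is any $h:\Z\to\R$ with $h(x)-h(x-1)=\si(x)$. A $+$ arrival and a $-$ arrival at $x$ act respectively by
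\begin{equation}\label{eq:update}
h(y)\mapsto\min\{h(y),\,h(x-1)+y-x-1\},\qquad h(y)\mapsto\max\{h(y),\,h(x-1)-y+x+1\},
\end{equation}
for $x\le y<x+n$, and likewise at the periodic copies of $x$. The anchored height $H$ obeys the same rules with $1\le x\le y$. These maps are monotone and commute with the addition of constants.

Every jump is undone by a jump of the mirror image dynamics, in which spins move to the left, and the two dynamics have the same total jump rate. Hence all i.i.d.\ measures are stationary, and the time reversed process is the mirror image process. We denote the two semigroups by $P_t$ and $P_t^*$. Under the mirror image dynamics the drift of $h(0)$ is
\[
j=2\sum_{k=1}^n\big(\one\{\si\equiv+\text{ on }[1,k]\}-\one\{\si\equiv-\text{ on }[1,k]\}\big)
=\sum_{i\ge1}2^{3-i}\si(i)+w,\qquad w:=j^{(\ge3)} .
\]
The linear coefficients of $j$ sum to $8$, and $\kappa(w)=4\sum_k2^{-k}\binom k3=8$. The drift of $h(0)$ under the original dynamics is the mirror image of $-j$.

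\subsection{A single discrepancy}

Couple two processes whose initial states differ only at $0$ and are uniform elsewhere. The coupling preserves the order of spin configurations \cite[\S2]{CDK} and their total magnetizations, so there is exactly one discrepancy at all times. Let $Q_t+\lfloor8t\rfloor$ be its displacement, and let $V(t)=\E Q_t^2$. Then $\E\,\si_0(0)\si_t(x+\lfloor8t\rfloor)=\Pr(Q_t=x)$. Define
\[
\Delta_t(x)=h_t(x+\lfloor8t\rfloor)-h_0(x),\qquad Z_t(\si)=\E[\Delta_t(0)\mid\si_0=\si],\qquad g_{t,y}=\one\{y=0\}+\nabla_yZ_t .
\]

\begin{lemma}\label{L:basic}
Let $t\le T$, $|y|\le n/2$ and $q\ge1$.
\begin{enumerate}
\item[(a)] $\E|\partial_yZ_t|^q\le\E|\partial_y\Delta_t(0)|^q\le\Pr(|Q_t|\ge|y|)$, where $\partial_y$ acts on $\si_0$.
\item[(b)] $g_{t,y}\ge0$ and $\E g_{t,y}=\Pr(Q_t=-y)$.
\item[(c)] $Z_t$ is odd and $\kappa(Z_t)=-8t$. For integer $t$, $\E Q_t=0$.
\end{enumerate}
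\end{lemma}

\begin{proof}
By stationarity and a union bound over arrivals, w.o.p.\ no block of $J^2$ equal spins appears before time $T$. On this event each arrival acts within distance $J^2$. So w.o.p.\ a discrepancy travels at most $N^4$, and winding around the cycle can be ignored.

Near the origin, changing $\si_0(y)$ from $-$ to $+$ raises the height by $2$ at and to the right of the discrepancy. Hence
\[
\partial_y\Delta_t(0)=\one\{y+Q\le0\}-\one\{y\le0\},
\]
where $Q$ has the law of $Q_t$. This proves (a). It also gives the mean of $g_{t,y}$, because $\E\nabla_yf=\E\partial_yf-\E\partial_{y+1}f$. Now $2g_{t,y}$ is the expected change of $h_t(\lfloor8t\rfloor)$ when $h_0(y)$ is raised by $2$. It is nonnegative by \eqref{eq:update}.

Oddness follows from spin flip symmetry. For i.i.d.\ spins of mean $m$, stationarity gives
\[
\sum_A\hat Z_t(A)m^{|A|}=\lfloor8t\rfloor m-t\sum_A\hat j(A)m^{|A|}.
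\]
Comparing the coefficients of $m$ and $m^3$ proves the rest of (c).
\end{proof}

\section{A Priori Bounds}\label{S:apriori}

The next lemma writes the nonlinear part of the current as a divergence, up to a term which is spread over a length $R$. It is proved in \S\ref{S:flow}.

\begin{lemma}\label{L:flow}
Let $J^3\le R\le N^2$. For every sequence $a$ we have
\[
w[a]=\sum_y\big(d_yB_y+\si(y)B'_y\big),
\]
where $B_y$ is centered, $B'_y$ does not depend on $\si(y)$, and for all $q\ge2$
\[
\|B_y\|_q\le Cq^4\sqrt{\log R}\max_{|x-y|\le3R}|a(x)|,\qquad
\|B'_y\|_q\le Cq^4R^{-1}\max_{|x-y|\le3R}|a(x)| .
\]
\end{lemma}

\begin{proposition}\label{P:apriori}
Let $t\le T$ and $\rho_t=J^7\sqrt{t+1}$.
\begin{enumerate}
\item[(a)] W.o.p.\ $|Q_t|\le\rho_t$.
\item[(b)] Up to a negligible error, $\Delta_t(0)$ is a function of the initial spins and the arrivals in the tube $\{(x,s):|x-8s|\le2\rho_t\}$. Moreover $\|\Delta_t(0)\|_q\le C_q\sqrt{\rho_t}$, and
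\begin{equation}\label{eq:cov}
\E\,\Delta_t(0)\Delta_t(x)=\E(|Q_t|-|x|)_+ .
\end{equation}
In particular $\|\sum_xa(x)\Delta_t(x)\|^2\le V(t)\|a\|^2$.
\item[(c)] $\int_0^t\sum_y\|g_{s,y}\|^2ds\le\E|Q_t|$ and $\int_0^t\|1+\nabla_0Z_s[1]\|^2ds\le V(t)$.
\item[(d)] If $t\ge J^6$, then $\|Q_t\|_q\lesssim\sqrt t\,(\log t)^{1/4}$ for each fixed $q$.
\end{enumerate}
\end{proposition}

Formula \eqref{eq:cov} is a version of the standard relation between current fluctuations and a second class particle, see e.g.\ \cite{BS}.

\begin{proof}
We begin with a differential inequality. Let $f$ be smooth, even and constant outside $[-n/4,n/4]$, and regard it as $n$-periodic. Put $\tilde Q_s=Q_s+\lfloor8s\rfloor-8s$. For any site $x$,
\[
\E f(\tilde Q_s)=\sum_yF(y)\langle\si(y),P_s\si(x)\rangle,\qquad F(y)=f(x-y-8s).
\]
We differentiate in $s$, using that the adjoint generator maps $\si(y)$ to $\tau_yj-\tau_{y-1}j$. We then choose $x=\lfloor8s\rfloor$, so that $P_s\si(x)=\si(0)+Z_s-\tau_{-1}Z_s$. Summation by parts gives
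\[
\frac d{ds}\E f(\tilde Q_s)=\E\Big[\sum_{i\ge1}2^{3-i}\big(f(\tilde Q_s+i)-f(\tilde Q_s+i-1)\big)-8f'(\tilde Q_s)\Big]-\langle w[a],Z_s\rangle,
\]
where $a(y)=F(y+1)-2F(y)+F(y-1)$.

Let $R$ be as in Lemma \ref{L:flow} and put $a^*(y)=\sup_{|z-y|\le4R}|f''(z)|$. The first term is at most $C\E a^*(Q_s)$ in absolute value. For the second, Lemma \ref{L:flow} gives
\[
\langle w[a],Z_s\rangle=\sum_y\langle B_y,g_{s,y}\rangle+\sum_y\langle B_y',\partial_yZ_s\rangle .
\]
For $\lambda\ge1$, truncate $B_y$ at $\lambda\sqrt{\log R}\,a^*(y)$ and $B'_y$ at $\lambda a^*(y)/R$. We use Lemma \ref{L:basic} on the truncated parts, which is where $g_{s,y}\ge0$ enters. We use Cauchy--Schwarz and the moment bounds of Lemma \ref{L:flow} on the rest. The result is
\begin{multline}\label{eq:diffineq}
\Big|\frac d{ds}\E f(\tilde Q_s)\Big|\le C\lambda\,\E\Big[\sqrt{\log R}\,a^*(Q_s)+\frac1R\sum_{|y|\le|Q_s|}a^*(y)\Big]\\
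+Ce^{-c\lambda^{1/4}}\sum_ya^*(y)\Big(\sqrt{\log R}\,\|g_{s,y}\|+\frac1R\Big).
\end{multline}

(a) Fix $k$ and take $R=J^5\sqrt{t+1}$ and $\lambda=J^8$. Let $f(x)$ be comparable to $\min(e^{|x|/R},N^k)$, constant for $|x|\ge(kJ+1)R$, and such that $|f''|\le CR^{-2}f$. The last term of \eqref{eq:diffineq} is negligible, and the first is at most $CJ^9R^{-2}\E f(\tilde Q_s)$. So $\E f(\tilde Q_t)\le C$, and $\Pr(|Q_t|>\rho_t)\le CN^{-k}$.

(b) We use the Poincar\'e inequality for independent signs and for a Poisson process \cite[Theorem 18.7]{LP}. It bounds the expected variance of $\Delta_t(0)$, given the data in the tube, by the sum of two terms. One is $\sum_{|y|>2\rho_t}\|\partial_y\Delta_t(0)\|^2$, which is negligible by (a). The other is the integral, over $(x,s)$ outside the tube, of the mean square change caused by an extra arrival at $(x,s)$.

Put $z=\lfloor8t\rfloor-\lfloor8(t-s)\rfloor$. W.o.p.\ the extra arrival leaves $h_s(z)$ unchanged and flips at most two spins, both further than $\rho_t$ from $z$. Now $h_t(\lfloor8t\rfloor)-h_s(z)$ is a copy of $\Delta_{t-s}(z)$ for the uniform configuration $\si_s$. By (a), Lemma \ref{L:basic} and a union bound, w.o.p.\ no such pair of flips changes it. So the second term is negligible too.

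From now on we may treat $\Delta_t(x)$ as a centered sequence with range of dependence $5\rho_t$, and $Z_t$ as supported in $[-2\rho_t,2\rho_t]$. For $x=\lceil5\rho_t\rceil$, Jensen's inequality gives $\|\Delta_t(0)\|_q\le\|\Delta_t(0)-\Delta_t(x)\|_q$. This is at most $C_q\sqrt x$, since
\begin{equation}\label{eq:incr}
\Delta_t(y)-\Delta_t(y-1)=\si_t(y+\lfloor8t\rfloor)-\si_0(y).
\end{equation}
By \eqref{eq:incr}, both sides of \eqref{eq:cov} have second difference $\Pr(Q_t=x)+\Pr(Q_t=-x)-2\cdot\one\{x=0\}$. Both vanish for $|x|>5\rho_t$, so they agree.

(c) Consider the martingale $s\mapsto h_s(z)+(\tau_zZ_{t-s})(\si_s)-h_0(0)$, with $z$ as above, which ends at $\Delta_t(0)$. When $\si_s(z+y)\ne\si_s(z+y+1)$, these two spins are exchanged at rate $1$, and the martingale jumps by $\pm2\tau_zg_{t-s,y}$. Keeping only these jumps in the quadratic variation and using \eqref{eq:cov} gives the first bound. The same argument for $\sum_x\Delta_t(x)$ gives the second.

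(d) Let $q$ be even and take $R=\sqrt t$ and $\lambda=(\log J)^8$. Let $f(x)=x^q$ for $|x|\le2\rho_t$, with $f$ constant for $|x|\ge4\rho_t$ and $|f''(x)|\le C|x|^{q-2}$. By (a), (c) and Cauchy--Schwarz, the integral over $[0,t]$ of the last term of \eqref{eq:diffineq} is a tiny multiple of $t^{q/2}$. Hence $m=\sqrt t+\sup_{s\le t}\|Q_s\|_q$ satisfies
\[
m^q\lesssim t\sqrt{\log t}\;m^{q-2}+\sqrt t\,m^{q-1}.\qedhere
\]
\end{proof}

\section{The Averaged Generator}\label{S:generator}

We need two facts about stirring, proved in \S\ref{S:stir}. Let $w_r$ be the average of $\si_A$ over the three-point subsets $A$ of $[1-r,r]$. Then $\kappa(w_r)=\kappa^*(w_r)=1$ and $\|w_r\|\le Cr^{-3/2}$.

\begin{lemma}\label{L:stir}
Let $0<s\le N^4$ and $r\ge1$.
\begin{enumerate}
\item[(a)] If every $A$ with $\hat f(A)\ne0$ has at least $k$ points and diameter at most $r$, then $\|U_sf\|^2\le C_k(r/\sqrt s)^{k-1}\|f\|^2$.
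\item[(b)] If every such $A$ has at least three points and is covered by two intervals of length $r$, then $\|U_sf\|^2\le C(r/\sqrt s)\|f\|^2$.
\item[(c)] If $f=f^{(3)}$ is supported in an interval of length $r$, then
\[
\sqrt s\,\|U_sf[a]\|\le C\big(|\kappa(f)|+\min(1,r/\sqrt s)^{1/2}\kappa^*(f)\big)\|a\| .
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:dyadic}
For $2\le r\le R\le N$ we have $w_r=w_R+\sum_yd_y\beta_y$, where the $\beta_y$ have degree two, all terms are supported in $[-R,R]$, and $\sum_y\|\beta_y\|\le C\log(2R/r)$.
\end{lemma}

Put $\Lambda=\lfloor J^{3/4}\rfloor$ and fix a length $R\in[e^\Lambda,N]$. All estimates will be uniform in $R$. Note that $M^C/R^c$ is tiny. Let $\cT_R$ consist of the $\Lambda$ largest powers of $2$ not exceeding $R^2M^{-18}$, and let $\avg$ denote the average over $t\in\cT_R$. For integer $t$ let $\sP_t=P_t\tau_{8t}$ be the semigroup in the moving frame. We define
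\[
\cA_R=\avg\frac{\sP_t-1}t,\qquad D_R=\avg\frac{V(t)}{2t},\qquad Y_R=\avg\frac{Z_t^{(\ge3)}}t,\qquad r=RM^{-8}.
\]
By Proposition \ref{P:apriori}(d), $0\le D_R\lesssim\sqrt{\log R}$.

\subsection{The averaged current}

The following is a quantitative relative of the fluctuation--dissipation decomposition of \cite{LY}. The important point is that the part of high degree obeys the better bound.

\begin{lemma}\label{L:FD}
We have $Y_R=-8w_r-Sv+\zeta$, where $v$ and $\zeta$ are odd, have no linear part, and are supported in $[-R/M,R/M]$. For every sequence $a$,
\[
\cE(v^{(3)}[a])\lesssim J^{3/4}\|a\|^2,\qquad\cE(v^{(\ge5)}[a])\lesssim J^{1/4}\|a\|^2,\qquad\|\zeta[a]\|\le\frac{J^C}{MR}\|a\|.
\]
\end{lemma}

\begin{proof}
Let $\|a\|=1$, $t\in\cT_R$ and $z_t=Z_t^{(\ge3)}/t$. We first claim that
\begin{equation}\label{eq:allscales}
\sqrt s\,\|U_sz_t[a]\|\lesssim\sqrt J\qquad\text{for all }s\le N^4 .
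\end{equation}
Split $Z_t^{(\ge3)}$ into $O(\log J)$ pieces, according to the smallest $\rho\in\{2^i\sqrt tJ^{1/4}:i\ge0\}$ with $A\subset[-\rho,\rho]$. Each piece has squared norm $\lesssim t^2J/\rho^3$. For $i=0$ this holds because $\|Z_t\|^2\le\E|Q_t|$. For $i\ge1$ it holds because
\[
\sum_{|y|>\rho/2}\|\partial_yZ_t\|^2\le C\rho^{-3}\,\E Q_t^4 .
\]
Now \eqref{eq:local} and Lemma \ref{L:stir}(a) with $k=3$ give \eqref{eq:allscales}.

When $s$ is far from $t$ we can do better. By Proposition \ref{P:apriori}(b) and \eqref{eq:local}, $\|z_t[a]\|\le J^C/\sqrt t$ and $\kappa^*(z_t)\le J^C$. So the left side of \eqref{eq:allscales} is tiny for $s\le t/M$. For $s\ge Mt$, Lemma \ref{L:stir} and $\kappa(z_t)=-8$ give
\begin{equation}\label{eq:large}
\sqrt s\,\|U_sz_t^{(3)}[a]\|\le C,\qquad\sqrt s\,\|U_sz_t^{(\ge5)}[a]\|\le J^C\sqrt{t/s}.
\end{equation}
For each $s$, only $O(\log M)$ of the $\Lambda$ times $t$ lie in $[s/M,sM]$. Hence $Y=Y_R+8w_r$ satisfies
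\begin{equation}\label{eq:averaged}
\sqrt s\,\|U_sY^{(3)}[a]\|\lesssim1,\qquad\sqrt s\,\|U_sY^{(\ge5)}[a]\|\lesssim\sqrt J/\Lambda .
\end{equation}

Put $s_0=R^2M^{-4}$, $v=\int_0^{s_0}U_sY\,ds$ and $\zeta=U_{s_0}Y$. The supports are as claimed up to a negligible error, since w.o.p.\ stirring moves no spin by $R/2M$ before time $s_0$. By the spectral theorem, $\cE(\int_0^{s_0}U_sf\,ds)\le2\int_0^{s_0}\|U_sf\|^2ds$ for any $f$. We take $f=Y^{(3)}[a]$ and $f=Y^{(\ge5)}[a]$. The range $s\le\min\cT_R/M$ contributes a tiny amount. The remaining range has logarithmic length $O(\Lambda)$, so \eqref{eq:averaged} gives the bounds $\Lambda$ and $J/\Lambda$.

Finally $\kappa(Y)=0$, $\kappa^*(Y)\le J^C$, and $Y$ is supported in $[-r,r]$. So Lemma \ref{L:stir}(c) and \eqref{eq:large} give $\sqrt{s_0}\|\zeta[a]\|\le J^CM^{-3}$.
\end{proof}

\subsection{Smooth test functions}

A \emph{profile} is a smooth real function $\phi_0$ supported in $[-\log J,\log J]$, which is bounded, together with each of its derivatives, uniformly in $N$. Given a profile, put
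\[
\phi(x)=R^{-1/2}\phi_0(x/R),\qquad a(x)=\phi(x)-\phi(x+1),\qquad X=\si[\phi].
\]
Then $\|a\|_1\lesssim R^{-1/2}$, $\|a\|\lesssim R^{-1}$ and $\|a\|_\infty\le CR^{-3/2}$. Also $\|X\|_q\lesssim1$, and $|X|\le J$ w.o.p.

Let $\Phi:\R\to\mathbb C$ be a smooth function for which $\Phi'(0)$, $\Phi''(0)$ and $\sup|\Phi'''|$ are bounded uniformly in $N$.

\begin{definition}
A function is \emph{$R$-small} if it equals $f_0+\sum_yd_yB_y$, where all terms are supported in $[-2R\log J,2R\log J]$ and $R^2\|f_0\|+R(\sum_y\|B_y\|^2)^{1/2}$ is tiny.
\end{definition}

Multiplication by $\Phi'(X)$ or $\Phi''(X)$ preserves $R$-smallness. This follows from \eqref{eq:leibniz} and Cauchy--Schwarz, because w.o.p.\ these factors are at most $CJ^2$ and their gradients $\nabla_y$ are at most $CJ|a(y)|$.

\begin{proposition}\label{P:gen}
Let $b_y$ be the conditional expectation of $\Phi'(X)$ given the spins further than $3R/M$ from $y$. Up to an $R$-small error,
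\[
\cA_R\Phi(X)=D_R\Big(\Phi'(X)\si[\phi'']+\Phi''(X)\int(\phi')^2\Big)-8\Phi'(X)w_r[a]+\sum_yd_y\,b_y\nabla_yv[a].
\]
\end{proposition}

\begin{proof}
Fix $t\in\cT_R$, and put $\rho=\rho_t$ and $\Xi=\sum_xa(x)\Delta_t(x)$. By \eqref{eq:incr},
\[
\sP_t\Phi(X)=\E[\Phi(X+\Xi)\mid\si_0].
\]
By Proposition \ref{P:apriori}(b), $\|\Xi\|_q\le C_q\rho\|a\|\lesssim\rho/R$, and the same bound holds for $Z_t^{(\ge3)}[a]$. We expand in $\Xi$. Terms of norm $\lesssim(\rho/R)^{5/2}$ become $R$-small on division by $t$, and we drop them. This disposes of the third order remainder.

\emph{First order.} We have $\E[\Xi\mid\si_0]=Z_t[a]$. Since $\E Q_t=0$, its linear part is
\[
\sum_y\big(\E\phi(y+Q_t)-\phi(y)\big)\si(y)=\tfrac12V(t)\si[\phi''],
\]
up to an error of norm $\lesssim(\rho/R)^3$. In particular the linear part has norm $\lesssim(\rho/R)^2$.

\emph{Second order.} We have $\E\Xi^2=\E\sum_y(\phi(y+Q_t)-\phi(y))^2$, which equals $V(t)\int(\phi')^2$ up to an error $\lesssim(\rho/R)^3$. Up to an error of the same norm,
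\[
\E[\Xi^2\mid\si_0]=\Var(\Xi\mid\si_0)+\big(Z_t^{(\ge3)}[a]\big)^2 .
\]
Expand the right side as a sum over pairs of sites $x,x'$. The pairs with $|x-x'|\le5\rho$ give a sum $\sum_xa(x)F_x$, where the $F_x$ have range of dependence $C\rho$ and norm at most $C\rho^2\|a\|_\infty$. The standard deviation of this sum is $\lesssim(\rho/R)^{5/2}$.

The other pairs contribute only to the square. Their sum $F$ is centered, has norm $\lesssim(\rho/R)^2$, and satisfies the hypothesis of Lemma \ref{L:stir}(b) with intervals of length $5\rho$. With $s_0=R^2M^{-4}$, write
\[
F=U_{s_0}F+\sum_yd_y\nabla_y\int_0^{s_0}U_sF\,ds .
\]
The first term has norm at most a tiny multiple of $\|F\|$. The integral has Dirichlet form at most $s_0\|F\|^2$. So $F/t$ is $R$-small, and $\E[\Xi^2\mid\si_0]$ may be replaced by its mean.

\emph{The nonlinear term.} After averaging over $t$, it remains to consider $\Phi'(X)Y_R[a]$. We insert Lemma \ref{L:FD}. The term with $\zeta$ is $R$-small. Put $B_y=\nabla_yv[a]$, which is supported within distance $3R/M$ of $y$. By \eqref{eq:leibniz},
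\[
-\Phi'(X)Sv[a]=\sum_yd_y\,\overline{\Phi'(X)}_y\,B_y+\tfrac12\sum_yd_y^2\,B_y\nabla_y\Phi'(X).
\]
The spins within distance $3R/M$ of $y$ contribute $O(1/M)$ to the variance of $X$. So w.o.p.\ $|\overline{\Phi'(X)}_y-b_y|\le J^CM^{-1/2}$, and we may put $b_y$ in the first sum.

In the second sum, $\nabla_y\Phi'(X)=\Phi''(X)a(y)+O(a(y)^2)$ when $d_y\ne0$. The error contributes at most $J^CR^{-7/2}$ in norm. The variables $d_y^2B_y$ are centered, because $v$ has no linear part, and they have range of dependence $CR/M$. Hence
\[
\Big\|\sum_ya(y)d_y^2B_y\Big\|\le C\sqrt{R/M}\,\|a\|_\infty\,\cE(v[a])^{1/2}\le J^CM^{-1/2}R^{-2}.
\]
Thus the second sum is $R$-small.
\end{proof}

\section{The Diffusivity}\label{S:D}

\begin{proposition}\label{P:D}
$\displaystyle\Big|D_N^2-\frac{128\sqrt3}\pi J\Big|\lesssim J^{7/8}$.
\end{proposition}

We will pair Proposition \ref{P:gen}, for all $R$, with the single function
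\[
\chi=\frac1T\int_0^T\chi_t\,dt,\qquad\chi_t=\int_0^tP_s^*w[1]\,ds .
\]
Each $\chi_t$ is odd and translation invariant. It has no linear part, since $w[1]$ is orthogonal to the conserved quantity $\si[1]$. Let $Z_t^*(\si)=-Z_t(\si(1-\cdot))$ be the analogue of $Z_t$ for the mirror image dynamics. Then $\chi_t=(Z_t^*[1])^{(\ge3)}$, and therefore $\|\chi_t\|^2\le nV(t)$.

\subsection{Pairing with $\chi$}

In this section $s=R^2$ ranges over $I=[e^{2\Lambda},N^2]$. For a function $f$ and $s'\le N^4$, put
\[
\omega_f(s')=\sqrt{s'/n}\;\|U_{s'}f^{(\ge3)}[1]\| .
\]

\begin{definition}
An odd polynomial $f$ of degree at most $5$ is \emph{concentrated at $s=R^2$} if it is supported in an interval of length $CR\log J$, if $\|f\|\le M^CR^{-3/2}$, if $\kappa(f)$ is tiny, and if $\sup\omega_f\lesssim1$.
\end{definition}

\begin{lemma}\label{L:pair}
\begin{enumerate}
\item[(a)] $\|\nabla_0\chi\|\lesssim J^{1/4}$. If $F$ has degree at most $4$, then $|\langle F,\nabla_0\chi\rangle|\lesssim\|F\|$.
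\item[(b)] The number $\langle\zeta,\chi\rangle$ is tiny, and so is $\sqrt R\langle f,\chi\rangle$ for $R$-small $f$.
\item[(c)] If $f_s$ is concentrated at $s$, uniformly in $s\in I$, then
\[
|\langle f_s,\chi\rangle|\lesssim1\qquad\text{and}\qquad\int_I|\langle f_s,\chi\rangle|\,\frac{ds}s\lesssim\sqrt J .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Lemma \ref{L:basic} and Proposition \ref{P:apriori} to the mirror image dynamics. They show that $g=1+\nabla_0\chi$ is nonnegative, has mean $1$, and satisfies $\|g\|^2\le V(T)/T\lesssim\sqrt J$. By H\"older's inequality and hypercontractivity,
\[
|\langle F,g\rangle|\le\|F\|_q\,\|g\|_1^{1-2/q}\,\|g\|^{2/q}\le C_qJ^{1/q}\|F\|
\]
for every $q\ge2$. This proves (a).

It follows that $\cE(\chi)\lesssim n\sqrt J$, while $\cE(\chi^{(3)}+\chi^{(5)})\lesssim n$. Also $N^{-4}\|\chi\|^2\le n$. Now $\langle f,\chi\rangle=n^{-1}\langle f^{(\ge3)}[1],\chi\rangle$, and $(N^{-4}-S)^{-1}\le C\int_0^{N^4}U_{2s'}\,ds'$. Cauchy--Schwarz therefore gives
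\begin{equation}\label{eq:pair}
|\langle f,\chi\rangle|^2\lesssim\sqrt J\int_0^{N^4}\omega_f(s')^2\,\frac{ds'}{s'},
\end{equation}
and the factor $\sqrt J$ can be omitted if $f$ has degree at most $5$.

(b) If $f$ is supported in an interval of length $R'$, then Lemma \ref{L:stir}(a) and \eqref{eq:local} give
\begin{equation}\label{eq:omega}
\omega_f(s')\le C\min(\sqrt{s'},R')\,n^{-1/2}\|f^{(\ge3)}[1]\|\le C\min(\sqrt{s'},R')\sqrt{R'}\,\|f\| .
\end{equation}
Together with \eqref{eq:pair}, this handles $\zeta$ and the part $f_0$ of an $R$-small function. The other part contributes at most $\|\nabla_0\chi\|\sum_y\|B_y\|$, which is a tiny multiple of $R^{-1/2}$.

(c) By \eqref{eq:omega}, $\omega_{f_s}(s')\le M^C\sqrt{s'/s}$. We have $\kappa^*(f_s)\le M^C$ by \eqref{eq:local}. So parts (a) and (c) of Lemma \ref{L:stir}, applied in degrees $5$ and $3$ respectively, show that $\omega_{f_s}(s')$ is tiny for $s'\ge M^{C'}s$. Thus $\omega_{f_s}(s')$ is always $\lesssim1$, and it is tiny unless $|\log(s'/s)|\le C\log M$. The first claim follows from \eqref{eq:pair}.

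For the second, apply \eqref{eq:pair} to $f=\int_I\pm f_s\,ds/s$, with the signs of $\langle f_s,\chi\rangle$. By what we have just said, $\omega_f(s')\lesssim\min(1,\sqrt{s'})$.
\end{proof}

\subsection{Proof of Proposition \ref{P:D}}

Let $\phi_0$ be $p_1$ multiplied by a smooth even cutoff which equals $1$ on $[-\frac12\log J,\frac12\log J]$, so that $\phi_0$ is a profile. Take $\Phi(x)=x^3-3x\int\phi_0^2$, and put
\[
\Psi_s=R^{-3/2}\Phi(X),\qquad\Theta_s=\sqrt R\,\Phi'(X)w_r[a],\qquad\cD(s)=\frac{V(T)}{2T}-8\langle\Psi_s,\chi\rangle .
\]
Without the cutoff, $\Psi_s$ would equal $\si[p_s]^3-3\si[p_s]\int p_s^2$. The heat equation therefore gives
\begin{equation}\label{eq:heat}
R^{-1/2}\,s\partial_s\Psi_s=\Phi'(X)\si[\phi'']+\Phi''(X)\int(\phi')^2
\end{equation}
up to an $R$-small error due to the cutoff.

\paragraph{Step 1: $w_r-\Psi_s$, $s\partial_s\Psi_s$ and $\Theta_s$ are concentrated at $s$.}
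The conditions on degree, support and norm are immediate. The cubic coefficients of $\Psi_s$ are $6\prod_{x\in A}R^{-1}\phi_0(x/R)$. By Riemann sums, $\kappa(\Psi_s)-1$ and $\kappa(s\partial_s\Psi_s)$ are tiny, and $\kappa^*$ of each of the first two functions is bounded. So their $\omega$ is bounded, by Lemma \ref{L:stir}(c).

The reflection $x\mapsto-x$ fixes $X$ and changes the sign of $w_r[a]$. Hence $\kappa(\Theta_s)=0$. To bound $\omega_{\Theta_s}$ we use Lemma \ref{L:dyadic} and \eqref{eq:leibniz}. With $B_y=\sum_xa(x)\tau_x\beta_{y-x}$,
\begin{equation}\label{eq:band}
\Phi'(X)w_r[a]=\Big(\Phi'(X)w_R[a]+\tfrac12\sum_yd_y^2B_y\nabla_y\Phi'(X)\Big)+\sum_yd_y\,\overline{\Phi'(X)}_y\,B_y .
\end{equation}
By hypercontractivity and Young's inequality, $\sum_y\|B_y\|_q\lesssim R^{-1/2}$ and $\sum_y\|B_y\|_q^2\lesssim R^{-2}$. So the term in parentheses has norm $\lesssim R^{-2}$. These bounds hold for every $\Phi$ and every profile allowed in \S\ref{S:generator}.

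By \eqref{eq:omega}, the term in parentheses contributes $\lesssim1$ to $\omega_{\Theta_s}$. So does the last sum. Indeed, \eqref{eq:leibniz} and the bound $\cE(U_{s'}F)\le\|F\|^2/s'$ show by duality that any $f=\sum_yd_yF_y$ has $\omega_f\le\sum_y\|F_y\|$.

\paragraph{Step 2: $|D_R-\cD(s)|\lesssim J^{3/8}$.}
Run the stationary process for all real times, and let
\[
\cH_t=\sum_{x\in\Z_n}\big(h_t(x)-h_0(x)\big)+8t\,\si_0[1],\qquad\tilde V(t)=n^{-1}\E\cH_t^2 .
\]
The process $\cH$ has stationary increments. By \eqref{eq:cov}, $\tilde V=V$ at integer times up to $T$, and $\tilde V(t)\le J^C(t+1)$ for $t\le T$. Given $\si_0$, the variables $\cH_t$ and $\cH_{-t'}$ are independent. For $t\in\cT_R$ and $t'\ge0$ their conditional means are $Z_t[1]$ and $\chi_{t'}$. Therefore
\[
\langle Z_t,\chi_{t'}\rangle=\tfrac12\big(\tilde V(t)+\tilde V(t')-\tilde V(t+t')\big).
\]
We average over $t'\in[0,T]$ and use that $\tilde V^{1/2}$ satisfies the triangle inequality. This gives
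\[
\frac{\langle Z_t,\chi\rangle}t=\frac{V(t)}{2t}-\frac1{2tT}\int_0^t\big(\tilde V(T+t')-\tilde V(t')\big)dt'=\frac{V(t)}{2t}-\frac{V(T)}{2T}+o(1).
\]
Hence $\langle Y_R,\chi\rangle=D_R-V(T)/2T+o(1)$.

On the other hand, Lemma \ref{L:FD} gives
\[
\langle Y_R,\chi\rangle=-8\langle w_r,\chi\rangle+\langle\nabla_0v[1],\nabla_0\chi\rangle+\langle\zeta,\chi\rangle .
\]
By Lemma \ref{L:pair}(a), $v^{(3)}$ contributes $\lesssim J^{3/8}$ to the middle term, and $v^{(\ge5)}$ contributes $\lesssim J^{1/8}J^{1/4}$. The last term is tiny. By Step 1, replacing $w_r$ by $\Psi_s$ costs $\lesssim1$. This proves the claim.

\paragraph{Step 3: $\sqrt R\,\langle\cA_R\Phi(X),\chi\rangle+4\sqrt3/\pi$ is tiny.}
Since $\chi$ is translation invariant, $\langle\sP_tF,\chi\rangle=\langle F,P_t^*\chi\rangle$. By the definition of $\chi$,
\[
(P_t^*-1)\chi=-\chi_t+\frac1T\int_0^tP_{t'}^*\chi_T\,dt' .
\]
We pair this with $\sqrt R\,\Phi(X)/t$. By \eqref{eq:local}, the integral contributes $\lesssim R\sqrt{V(T)}/T$, which is tiny. For the first term,
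\[
\frac{\sqrt R}t\langle\Phi(X),\chi_t\rangle=\sum_{|A|=3}\frac{\widehat{Z_t^*}(A)}t\cdot6\sqrt R\sum_x\prod_{y\in A}\phi(x+y).
\]
Each $A$ here lies in $[-3\rho_t,3\rho_t]$. So the second factor equals $6\int p_1^3=\sqrt3/2\pi$ up to a tiny error. The claim follows, because $\kappa(Z_t^*)=8t$ and $\kappa^*(Z_t^*)\le J^Ct$.

\paragraph{Step 4: the error terms.}
Multiply Proposition \ref{P:gen} by $-8\sqrt R$ and pair it with $\chi$. By \eqref{eq:heat}, Step 3 and Lemma \ref{L:pair}(b),
\begin{equation}\label{eq:ode}
D_R\,s\,\cD'(s)=\frac{32\sqrt3}\pi-64\langle\Theta_s,\chi\rangle+8\langle\Gamma_s,\nabla_0\chi\rangle
\end{equation}
up to a tiny error, where
\[
\Gamma_s=\sqrt R\sum_y\tau_{-y}\big((b_y-\E b_y)\nabla_yv[a]\big).
\]
We were free to center $b_y$, because $\E b_y=\E\Phi'(X)$ is tiny.

Write $\Gamma_s=\Gamma_s^{\rm lo}+\Gamma_s^{\rm hi}$ according to $v=v^{(3)}+v^{(\ge5)}$. Then $\Gamma_s^{\rm lo}$ has degree at most $4$. The factors $b_y$ and $\nabla_yv[a]$ are independent, and $\lesssim R$ values of $y$ contribute. So Lemma \ref{L:FD} gives
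\[
\|\Gamma_s^{\rm lo}\|\lesssim J^{3/8},\qquad\|\Gamma_s^{\rm hi}\|\lesssim J^{1/8}.
\]
Both functions are supported in $[-4R\log J,4R\log J]$. Both have conditional mean zero given the spins in $[-3R/M,3R/M]$. Consequently, the functions belonging to $s$ and $s'$ are orthogonal when $s>M^3s'$. Integration over $I$ against $ds/s$ therefore multiplies the norm bounds by $\lesssim\sqrt J$. By Lemma \ref{L:pair}(a),
\[
\Big|\int_I\langle\Gamma_s,\nabla_0\chi\rangle\frac{ds}s\Big|\lesssim\sqrt J\,\big(J^{3/8}+J^{1/8}J^{1/4}\big)\lesssim J^{7/8}.
\]
By Step 1 and Lemma \ref{L:pair}(c), both $\int_I|\langle\Theta_s,\chi\rangle|\,ds/s$ and $\int_I|\cD'(s)|\,ds$ are $\lesssim\sqrt J$.

\paragraph{Step 5: integration.}
Integrate \eqref{eq:ode} over $I$ against $ds/s$. By Steps 2 and 4, replacing $D_R$ by $\cD(s)$ costs $\lesssim J^{7/8}$. We obtain
\[
\Big|\cD(N^2)^2-\cD(e^{2\Lambda})^2-\frac{64\sqrt3}\pi(2J-2\Lambda)\Big|\lesssim J^{7/8}.
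\]
By Step 2 and the bound $D_R\lesssim\sqrt{\log R}$, we have $\cD(e^{2\Lambda})^2\lesssim J^{3/4}$ and $|\cD(N^2)^2-D_N^2|\lesssim J^{7/8}$. The proposition follows. \qed

\section{The Gaussian Limit on the Cycle}\label{S:cycle}

From now on $R=N$ and $D=D_N$. For an integer time $k$, let
\[
X_k(f)=N^{-1/2}\sum_xf(x/N)\,\si_k(x+8k).
\]
We consider integer times $K\ge0$ for which $\theta=DK/N^2$ stays bounded. By Proposition \ref{P:D}, this means $K\le CN^2J^{-1/2}$.

\begin{proposition}\label{P:OU}
Let $f$ be a profile supported in $[-\frac14\log J,\frac14\log J]$. Let either $\Phi(x)=x$ and $c_\theta=1$, or
\[
\Phi(x)=e^{ix},\qquad c_\theta=\exp\Big(\tfrac12\int(p_\theta*f)^2-\tfrac12\int f^2\Big).
\]
Let $G=\Phi(\sum_lX_{k_l}(f_l))$, with finitely many fixed $f_l\in C_c^\infty(\R)$ and $-N^2\le k_l\le0$. Then
\[
\E\big[G\,\Phi(X_K(f))\big]=c_\theta\,\E\big[G\,\Phi(X_0(p_\theta*f))\big]+O(J^{-1/10}).
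\]
\end{proposition}

\begin{proof}
For $t\ge0$ let $G_t(\si)=\E[G\mid\si_t=\si]$, so that $G_t=P_t^*G_0$. Keeping only nearest neighbor jumps gives $\frac d{dt}\|G_t\|^2\le-2\cE(G_t)$. Hence there is $t_0\in[0,1]$ with $\sum_{k\ge0}\cE(G_{k+t_0})\le C$. Let $\tilde G_k=\tau_{-8k}G_{k+t_0}$. We claim that
\begin{equation}\label{eq:Gbounds}
\sum_{k<K}\sum_y\|\nabla_y\tilde G_k\|^2\le C,\qquad\sum_{k<K}\sum_y\|\nabla_y\tilde G_k\|_1^2\le CJ^{-1/2}.
\end{equation}
Only the second bound needs proof. Each $X_{k_l}(f_l)$ is a linear combination of heights, whose coefficients $a_l$ satisfy $\|a_l\|\le C/N$. We apply Lemma \ref{L:basic}(b) to the reversed process. Since $\Phi$ is Lipschitz, it bounds $\|\nabla_y\tilde G_k\|_1$ by $\sum_l(|a_l|*\pi_l)(y)$, for some probability vectors $\pi_l$. Young's inequality gives the claim.

For $0\le\vartheta\le\theta$ put $F_\vartheta=c_\vartheta\Phi(X_0(p_\vartheta*f))$, regarded as a function of the spins. At a tiny cost in $F_\vartheta$ and its derivatives in $\vartheta$, we cut off $p_\vartheta*f$ so that it is a profile. Then $DN^{-2}\partial_\vartheta F_\vartheta$ is the main term of Proposition \ref{P:gen}, up to an $N$-small error. That proposition, Lemma \ref{L:FD}, \eqref{eq:band} and hypercontractivity give
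\[
\cA_NF_\vartheta-DN^{-2}\partial_\vartheta F_\vartheta=f_0+\sum_yd_y(B_y^{\rm lo}+B_y^{\rm hi}),
\]
where, for each fixed $q$,
\[
\|f_0\|\lesssim N^{-2},\qquad\sum_y\|B_y^{\rm lo}\|_q^2\lesssim J^{3/4}N^{-2},\qquad\sum_y\|B_y^{\rm hi}\|^2\lesssim J^{1/4}N^{-2}.
\]
Here $B_y^{\rm lo}$ comes from $v^{(3)}$ and $w_r$, while $B_y^{\rm hi}$ comes from $v^{(\ge5)}$ and the $N$-small error.

Take $\vartheta=\vartheta_k=D(K-k)/N^2$, multiply by $\tilde G_k$, and call the expectation $\eps_k$. We use \eqref{eq:Gbounds}, with Cauchy--Schwarz for $B^{\rm hi}$, and with H\"older's inequality as in Lemma \ref{L:pair}(a) for $B^{\rm lo}$. This gives
\[
\sum_{k<K}|\eps_k|\lesssim J^{-1/2}+J^{-1/8}+J^{1/8}\,J^{-(1-2/q)/4}.
\]
For large $q$ the sum is therefore $O(J^{-1/10})$.

Finally, let $m_k=\E[F_{\vartheta_k}\tilde G_k]$ and $t_*=\max\cT_N$. For integer $t\le t_*$ we have $m_{k+t}=\E[(\sP_tF_{\vartheta_{k+t}})\tilde G_k]$. Over such a time, the linear statistics which enter $F_\vartheta$ and $\partial_\vartheta F_\vartheta$ change by $\lesssim\rho_t/N$ in every $L^q$. So $(\sP_t-1)F_\vartheta$ and $(\sP_t-1)\partial_\vartheta F_\vartheta$ have tiny norms. It follows that $m_{k+t}-m_k$ is tiny. It also follows, by Taylor expansion in $\vartheta$, that
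\[
N^2\Big(\avg\frac{m_{k+t}-m_k}t-\eps_k\Big)
\]
is tiny. Summing over $0\le k<K-t_*$, the differences telescope, and we get $m_K-m_0=O(J^{-1/10})$. The shift by $t_0$ changes $m_0$ and $m_K$ by tiny amounts.
\end{proof}

We can now remove the logarithmic losses from the a priori bounds.

\begin{lemma}\label{L:moments}
We have $\|Q_K\|_q\le C_qN$ for every $q$, and $\|\Delta_K(0)\|_3\le C\sqrt N$.
\end{lemma}

\begin{proof}
Use Proposition \ref{P:OU} with $\Phi(x)=x$ and $G=X_0(f_1)$, where $f_1$ is a smooth probability density on $[-1,1]$. Its left side is $N^{-1}\sum_xf_1(x/N)\,\E f((x+Q_K)/N)$. For $8\le\lambda\le\frac12\log J$, choose $f$ between the indicators of $[-\lambda/4,\lambda/4]$ and $[-\lambda/2,\lambda/2]$. We get
\[
\Pr(|Q_K|>\lambda N)\le Ce^{-c\lambda^2}+CJ^{-1/10},
\]
and by monotonicity this holds for all larger $\lambda$ too. The right side is at most $C\lambda^{-q}$ for $\lambda\le J^{1/(10q)}$. For larger $\lambda$, the bound $C\lambda^{-q}$ follows from $\|Q_K\|_{2q}\lesssim N$, which is given by Proposition \ref{P:apriori}. This proves the first claim.

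For $1\le\lambda\le N$, let $\bar\Delta$ be the average of $\Delta_K(x)$ over $0\le x<\lambda^{1.8}N$. By Proposition \ref{P:apriori}(b), $\Var\bar\Delta\le CN\lambda^{-1.8}$. By \eqref{eq:incr}, $\Delta_K(0)-\bar\Delta$ is a difference of two weighted sums of independent signs, each of variance at most $\lambda^{1.8}N$. Hence $\Pr(|\Delta_K(0)|>\lambda\sqrt N)\le C\lambda^{-3.8}$. For $\lambda>N$ this bound follows from Proposition \ref{P:apriori}(b).
\end{proof}

\begin{lemma}\label{L:heights}
Normalize $h_0(0)=0$. Suppose that $DK_l/N^2\to\theta_l>0$ and $x_l/N\to u_l$ for finitely many $l$. Let $W$ be a two-sided standard Brownian motion independent of $\cG$. Then, jointly with the locally uniform convergence in law of $N^{-1/2}h_0(N\,\cdot)$ to $W$,
\[
\big(N^{-1/2}h_{K_l}(8K_l+x_l)\big)_l\ \Longrightarrow\ \big((p_{\theta_l}*W)(u_l)+\cG_{\theta_l}(u_l)\big)_l .
\]
\end{lemma}

\begin{proof}
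Let $\mathfrak h_\theta=p_\theta*W+\cG_\theta$. Its spatial derivative is the stationary Ornstein--Uhlenbeck process. This process is white noise at each time, and it satisfies the identity of Proposition \ref{P:OU} exactly. By induction on the number of times, the joint characteristic functions of the variables $X_0(f)$ and $X_{K_l}(f_l)$ converge to those of this process. In the induction we approximate $p_\theta*f$ in $L^2(\R)$ by fixed functions in $C_c^\infty$.

It remains to recover the heights. Let $a$ be the difference of two smooth averaging kernels centered at $x_l$, of widths $\eps N$ and $N/\eps$. By \eqref{eq:incr}, Proposition \ref{P:apriori}(b) and Lemma \ref{L:moments},
\[
N^{-1/2}\Big\|\Delta_{K_l}(x_l)-\sum_xa(x)\Delta_{K_l}(x)\Big\|\le C\sqrt\eps .
\]
Since $\sum a=0$, the rescaled sum equals $X_{K_l}(f)-X_0(f)+o(1)$ for some $f\in C_c^\infty$. The same approximation holds for $\mathfrak h_\theta-\mathfrak h_0$, which is stationary in space with a continuous integrable covariance. We let $N\to\infty$ and then $\eps\to0$. Tightness of $N^{-1/2}h_0(N\,\cdot)$ is given by Donsker's theorem.
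\end{proof}

\section{Proof of Theorem \ref{T:EW}}\label{S:main}

Take $N=\lfloor\ell\rfloor$. Then $2J/\log L\to1$ and $L=o(N^2)$. By Proposition \ref{P:D},
\[
\frac{DL}{8N^2}\longrightarrow1 .
\]
So each point in the theorem has the form $H_K(8K+x)$, with $DK/N^2\to\theta$ and $x/N\to u$.

We run $H$ and a process $h$ on the cycle with the same clocks on $[1,N^2]$, and with independent initial states.

\begin{lemma}\label{L:compare}
Let $m\le N^2$. If $h_0\ge H_0$ on $[0,m]$ and $h_s(0)\ge0$ for all $s\le t$, then $h_t\ge H_t$ on $[0,m]$.
\end{lemma}

\begin{proof}
An arrival acts on $h(y)$, $1\le y\le m$, through its periodic copy $x\in(y-n,y]$. If $x\ge1$, the same monotone map acts on $H(y)$. If $x\le0$, then $H(y)$ does not change. In that case $h(y)$ decreases only if the spins in $[1,y]$ are all $+$ after the update. But then $h(y)=h(0)+y\ge y\ge H(y)$.
\end{proof}

To check the hypothesis at the wall, note that $h_s(0)=h_0(-\lfloor8s\rfloor)+\Delta_s(-\lfloor8s\rfloor)$. Moreover, w.o.p.
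\begin{equation}\label{eq:crude}
|\Delta_s(y)|\le(N+s)^{0.26}\qquad\text{for all $y$ and all $s\le T$}.
\end{equation}
At integer times this follows, with room to spare, from Proposition \ref{P:apriori}(b) and a union bound. Between integer times, w.o.p.\ no height changes by more than $J^3$. The bound \eqref{eq:crude} still holds w.o.p.\ if $\si_0$ is conditioned on an event of probability at least $N^{-C}$.

\begin{lemma}\label{L:flat}
Under $\mu_\infty$, w.o.p.\ $|H(x)|\le(N+x)^{0.3}$ for all $x\le N^2$.
\end{lemma}

\begin{proof}
Fix $x$, and put $t=2(N+x)$ and $z=x-8t$. Start $H$ from a state with values in $\{0,1\}$. As in the mixing time bound of \cite{CDK}, the first $x$ spins have forgotten their initial state once there have been arrivals at $1,2,\dots,x$ in this order. W.o.p.\ this happens before time $t$. So it is enough to bound $H_t(x)$.

Condition $\si_0$ on the event that $h_0(y)\ge h_0(z)$ for $|y-z|\le8t$, which has probability at least $c/t$. Normalize $h_0(z)=\frac12(N+x)^{0.3}$. By \eqref{eq:crude} and Lemma \ref{L:compare}, w.o.p.
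\[
H_t(x)\le h_0(z)+\Delta_t(z)\le(N+x)^{0.3}.
\]
The conditioning does not affect the law of $H$. Symmetry and a union bound finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:EW}]
Start $H$ from $\mu_\infty$. Fix finitely many points $(\theta_l,u_l)$ and a number $\eta>0$.

\emph{Step 1: a barrier.} Let $\psi(y)=\eta\sqrt{N+|y|}$, and normalize $h_0(0)=\psi(0)$. Let
\[
I_k=[(2^k-1)N,\,(2^{k+1}-1)N],\qquad0\le k\le k_*,
\]
where $k_*$ is the first index for which these intervals cover $[0,N^2]$. Let $E_k$ be the event that $h_0-\psi$ has oscillation at most $\eta2^{k/2}\sqrt N/10$ on $I_k$ and on $-I_k$. These events depend on disjoint sets of spins, which we call blocks. By Donsker's theorem each has probability at least $c_\eta>0$. On $E_0\cap\dots\cap E_k$,
\begin{equation}\label{eq:barrier}
\psi(y)/2\le h_0(y)\le2\psi(y)\qquad\text{for }|y|\le(2^{k+1}-1)N .
\end{equation}

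Let $h^k$ be the process with $\si_0$ conditioned on $E_0\cap\dots\cap E_k$. For $k=k_*$ this event has probability at least $N^{-C_\eta}$. By \eqref{eq:crude}, \eqref{eq:barrier} and Lemmas \ref{L:compare} and \ref{L:flat}, w.o.p.\ $H\le h^{k_*}$ at all our points.

\emph{Step 2: distant blocks hardly matter.} We couple the $h^k$ by using the same clocks, and by obtaining $h_0^k$ from $h_0^{k-1}$ through resampling block $k$. The law of these two initial states has density at most $c_\eta^{-k-1}$ with respect to the law of a uniform configuration and its unconditioned resampling on block $k$.

Consider one of our points, and put $\mathsf h^k=N^{-1/2}h_K^k(8K+x)$. For $k$ larger than a constant, resampling block $k$ does not change $h_0(x)$, so it acts only through $\Delta_K(x)$. We reveal the spins of the block one at a time and apply Burkholder's inequality and Lemma \ref{L:basic}(a). This gives
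\[
\|\mathsf h^k-\mathsf h^{k-1}\|_3\le Cc_\eta^{-k-1}\Big(\frac1N\sum_{|y|\in I_k}\Pr(|Q_K|\ge|y|/2)^{2/3}\Big)^{1/2}\le C_\eta2^{-k},
\]
where the last step uses Lemma \ref{L:moments} with $q$ large in terms of $c_\eta$. Hence
\begin{equation}\label{eq:trunc}
\|\mathsf h^{k_*}-\mathsf h^k\|_3\le C_\eta2^{-k}.
\end{equation}

For fixed $k$, Lemma \ref{L:moments} bounds $\|\mathsf h^k\|_3$. Therefore $\|\mathsf h^{k_*}\|_3$ is bounded. By Step 1 and the symmetry $H\mapsto-H$, the variables $N^{-1/2}H_K(8K+x)$ are bounded in $L^3$. This gives tightness and uniform integrability of their squares. It remains to identify an arbitrary subsequential limit $\mathsf H$ of the vector of these variables.

\emph{Step 3: the limit.} For fixed $k$, the conditioning event corresponds to a continuity set of positive probability for $W$. By Lemma \ref{L:heights}, the vector of the $\mathsf h^k$ converges in law to
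\[
\big(p_{\theta_l}*(\eta+W^k)(u_l)+\cG_{\theta_l}(u_l)\big)_l ,
\]
where $W^k$ is the conditioned Brownian motion. By \eqref{eq:barrier}, $|\eta+W^k(u)|\le2\eta\sqrt{1+|u|}$ for $|u|\le2^{k+1}-1$. Outside this interval $W^k$ has Brownian increments. So the first term has $L^1$ norm at most $C\eta+o(1)$ as $k\to\infty$.

Let $F$ be bounded, Lipschitz and increasing in each coordinate. We use Step 1 and \eqref{eq:trunc}, and let $N\to\infty$, then $k\to\infty$, then $\eta\to0$. This gives
\[
\E F(\mathsf H)\le\E F\big((\cG_{\theta_l}(u_l))_l\big).
\]
Both vectors are symmetric, so applying this to $-F(-\,\cdot)$ gives the reverse inequality. Such functions $F$ determine a law, and the theorem is proved.
\end{proof}

\section{Auxiliary results}\label{S:aux}

\subsection{Proof of Lemma \ref{L:flow}}\label{S:flow}

Group the monomials of $w$ by their leftmost and rightmost sites:
\[
w=\sum_{k\ge1}\sum_{l\ge k+2}\si(k)\,c_{kl}\,\si(l).
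\]
Expanding $j$ shows that $c_{kl}$ is a constant of modulus at most $2^{1-k}$ times
\[
\one\{\si\equiv+\text{ on }(k,l)\}-\one\{\si\equiv-\text{ on }(k,l)\}.
\]
Thus $c_{kl}$ is centered and $\|c_{kl}\|_q\le C2^{-l/q}$. The terms with $l>J^2$ are negligible.

Fix $k<l\le J^2$ and write $c=c_{kl}$. We move the two outer spins away from the middle along the P\'olya urn flow of \cite{LPe}. Consider the random path $(i,i')$ which starts at $(0,0)$ and increases $i$ with probability $(i+1)/(i+i'+2)$, and $i'$ otherwise. It is uniformly distributed on each line $i+i'=m$. We stop it at an independent uniform $m\in[R,2R]$. It visits $(i,i')$ with probability at most $1/(i+i'+1)$, and it stops there with probability at most $CR^{-2}$.

For each $x$, we telescope
\[
a(x)\,\si(x+k-i)\,(\tau_xc)\,\si(x+l+i')
\]
along the path and take the expectation over the path. A step in $i'$ produces a factor $d_y$ with $y=x+l+i'$. The total contribution of these steps to $B_y$ is
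\[
\sum_{0\le i'\le2R}a(x)\,(\tau_xc)\sum_{0\le i\le2R}\pi(i,i')\,\si(x+k-i),\qquad x=y-l-i',
\]
where $0\le\pi(i,i')\le1/(i+i'+1)$. This involves only sites to the left of $y$.

Let $\bar a=\max_{|x-y|\le3R}|a(x)|$. The term with index $i'$ has $L^q$ norm at most $C\sqrt q\,\bar a\|c\|_q(i'+1)^{-1/2}$. Within each residue class of $i'$ modulo $l$, the terms are martingale differences when the spins are read from left to right, because $c$ is centered. By Burkholder's inequality the sum has $L^q$ norm at most $Cq^{3/2}\bar a\|c\|_q\sqrt{l\log R}$. The steps in $i$ are treated symmetrically.

The endpoint of the path contributes to $\si(y)B'_y$, again with $y=x+l+i'$. The contribution to $B'_y$ is a sum of the same form, with $\pi(i,i')\le CR^{-2}$. Its $L^q$ norm is at most $Cq^{3/2}\bar a\|c\|_q\sqrt l/R$. It remains to sum over $k<l$, using $\sum_ll^{3/2}2^{-l/q}\le Cq^{5/2}$. \qed

\subsection{Proofs of Lemmas \ref{L:stir} and \ref{L:dyadic}}\label{S:stir}

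\begin{proof}[Proof of Lemma \ref{L:stir}]
We have $U_s\si_A=\sum_{A'}\pi_s(A,A')\si_{A'}$, where $\pi_s$ is the symmetric transition kernel of the stirred set $A_s$. Liggett's inequality \cite[Proposition VIII.1.7]{Lig} gives, for every set $E$,
\begin{equation}\label{eq:liggett}
\Pr_A(A_s\subset E)\le\prod_{x\in A}\Pr_x(\xi_s\in E),
\end{equation}
where $\xi$ is a single stirred particle. For $s\le n^2$ each factor is at most $C|E|/\sqrt s$.

(a) By the Schur test, $\|U_sf\|^2/\|f\|^2$ is at most the largest probability that $A_{2s}$ has diameter at most $r$. We follow $k$ of the points of $A$. We sum \eqref{eq:liggett} over a family of intervals $E$ of length $3r$ with bounded overlap, chosen so that every set of diameter $r$ lies in one of them. One factor sums to a constant, and the others give $C(r/\sqrt s)^{k-1}$.

(b) If $A_{2s}$ is covered by two intervals of length $r$, then among any three of its points two are within distance $r$. The argument for (a) with $k=2$ applies.

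(c) Summing \eqref{eq:liggett} over the translates of a three-point set $A'$ gives $\sum_x\pi_s(A,A'+x)\le C/s$. Therefore
\begin{equation}\label{eq:schur}
\|U_sf[a]\|^2\le\|a\|^2\sum_x|\langle U_sf,U_s\tau_xf\rangle|\le\frac Cs\,\kappa^*(U_sf)\,\kappa^*(f)\,\|a\|^2 .
\end{equation}

Suppose that two three-point sets differ in one point, and that the two unshared points are within distance $r$. We couple them as in \cite[\S VIII.2]{Lig}. They are stirred together, except that an edge joining the two unshared points acts independently on the two sets. The unshared points then move as independent walks until they meet, and after that the sets agree. So the total variation distance at time $s$ is at most $Cr/\sqrt s$. Changing one point at a time, the same bound holds for any two three-point subsets of an interval of length $r$.

Consequently $\kappa^*(U_sf)\le C\min(1,r/\sqrt s)\kappa^*(f)$ when $\kappa(f)=0$. In general, we choose a three-point set $A$ in the interval and apply \eqref{eq:schur} separately to $\kappa(f)\si_A$ and to $f-\kappa(f)\si_A$.
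\end{proof}

\begin{proof}[Proof of Lemma \ref{L:dyadic}]
By telescoping we may assume $R\le2r$. The coefficients of $w_r-w_R$ sum to zero. Stirring of three particles in $[1-R,R]$ has spectral gap at least $cR^{-2}$, see \cite{DSC}. So there is a cubic $f$ supported in this interval with $w_r-w_R=\sum_yd_y\nabla_yf$ and
\[
\sum_y\|\nabla_yf\|^2\le CR^2\|w_r-w_R\|^2\le C/R ,
\]
where both sums run over the edges of the interval. Take $\beta_y=\nabla_yf$ and use Cauchy--Schwarz.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee and T.~Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115, 2024.

\bibitem{BS} M.~Bal\'azs and T.~Sepp\"al\"ainen. Exact connections between current fluctuations and the second class particle in a class of deposition models. \emph{J. Stat. Phys.}, 127:431--455, 2007.

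\bibitem{BFLS} G.~T. Barkema, P.~L. Ferrari, J.~L. Lebowitz and H.~Spohn. Kardar-Parisi-Zhang universality class and the anchored Toom interface. \emph{Phys. Rev. E}, 90:042116, 2014.

\bibitem{Bur} D.~L. Burkholder. Sharp inequalities for martingales and stochastic integrals. \emph{Ast\'erisque}, 157--158:75--94, 1988.

\bibitem{CKM} G.~Cannizzaro, T.~Klose and Q.~Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945, 2026.

\bibitem{CMT} G.~Cannizzaro, Q.~Moulard and F.~Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344, 2025.

\bibitem{CD} N.~Crawford and W.~De~Roeck. Invariance principle for `push' tagged particles for a Toom interface. arXiv:1610.07765, 2016.

\bibitem{CDK} N.~Crawford, W.~De~Roeck and G.~Kozma. The Toom interface via coupling. arXiv:1501.04746, 2015.

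\bibitem{DLSS} B.~Derrida, J.~L. Lebowitz, E.~R. Speer and H.~Spohn. Dynamics of an anchored Toom interface. \emph{J. Phys. A}, 24:4805--4834, 1991.

\bibitem{DS} P.~Devillard and H.~Spohn. Universality class of interface growth with reflection symmetry. \emph{J. Stat. Phys.}, 66:1089--1099, 1992.

\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Comparison theorems for reversible Markov chains. \emph{Ann. Appl. Probab.}, 3:696--730, 1993.

\bibitem{LQSY} C.~Landim, J.~Quastel, M.~Salmhofer and H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Commun. Math. Phys.}, 244:455--481, 2004.

\bibitem{LY} C.~Landim and H.-T. Yau. Fluctuation-dissipation equation of asymmetric simple exclusion processes. \emph{Probab. Theory Related Fields}, 108:321--356, 1997.

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

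\bibitem{LPe} D.~A. Levin and Y.~Peres. P\'olya's theorem on random walks via P\'olya's urn. \emph{Amer. Math. Monthly}, 117:220--231, 2010.

\bibitem{Lig} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{Mou} Q.~Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847, 2026.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PBMH} M.~Paczuski, M.~Barma, S.~N. Majumdar and T.~Hwa. Fluctuations of a nonequilibrium interface. \emph{Phys. Rev. Lett.}, 69:2735, 1992.

\bibitem{QV} J.~Quastel and B.~Valk\'o. Diffusivity of lattice gases. \emph{Arch. Ration. Mech. Anal.}, 210:269--320, 2013.

\bibitem{SBLS} B.~Subramanian, G.~T. Barkema, J.~L. Lebowitz and E.~R. Speer. Numerical study of a non-equilibrium interface model. \emph{J. Phys. A}, 29:7475--7484, 1996.

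\end{thebibliography}

\end{document}
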